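\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Modified diagonals of Hilbert schemes of arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Voisin proved that the $m$-th modified diagonal of the Hilbert scheme $S^{[n]}$ of a $K3$ surface vanishes for $m>2n$. We extend this theorem to every smooth projective surface $S$: there is a constant $c$, independent of $n$, such that the vanishing holds for $m>2n+c$, and this range is exact for large $n$. We give explicit bounds for $c$, and show that $c=0$ if and only if $S$ satisfies the Beauville-Voisin relation. The main step is a nilpotence theorem for the modified diagonals of $S$ itself. It also implies that the Beauville components of positive index of a $2$-cycle on an abelian variety are smash-nilpotent.
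\end{abstract}

\section{Introduction}

We work over $\mathbb{C}$, and Chow groups have rational coefficients. Let $X$ be a connected smooth projective variety and let $a\in X$ be a point. The modified diagonals of Gross-Schoen \cite{GS} and O'Grady \cite{OG} can be written (see \cite[Lemma 2.1]{V}) as
\begin{equation}\label{eqdef}
\Gamma^m(X,a)=p_{1,\ldots,m*}\Big(\prod_{i=1}^m(p_{0i}^*\Delta_X-p_i^*a)\Big)\in\CH_{\dim X}(X^m),
\end{equation}
where the factors of $X^{m+1}$ are numbered from $0$ to $m$. If $\Gamma^m(X,a)$ vanishes, so does $\Gamma^{m+1}(X,a)$ \cite[Proposition 2.4]{OG}. The problem is thus to determine
$$\nu(X,a):=\sup\,\{m,\ \Gamma^m(X,a)\neq0\}.$$
The cohomology class of $\Gamma^m(X,a)$ is nonzero exactly for $m\leq\dim X+d$, where $d$ is the Albanese dimension of $X$ (see \cite{OG}, \cite{MY2}, \cite[Theorem 1.2]{V}). Hence $\nu(X,a)\geq\dim X+d$. Voisin obtained the following upper bounds.

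\begin{theo}[Voisin {\cite[Theorems 1.7 and 1.9]{V}}]\label{theoV}
(i) If $X$ is swept out by irreducible curves of genus $g$ supporting a $0$-cycle rationally equivalent to $a$, then $\nu(X,a)<(\dim X+1)(g+1)$.

(ii) If $X=S^{[n]}$ for a $K3$ surface $S$, and $a$ represents the canonical $0$-cycle of $X$, then $\nu(X,a)=2n$.
\end{theo}

Statement (ii) is a case of O'Grady's conjecture on hyper-K\"ahler manifolds. For $n=1$ it is the relation $\Gamma^3(S,o)=0$ of Beauville and Voisin \cite{BV}. Other proofs and refinements are given in \cite{BFMS} and \cite{NOY}. All of them start from this relation, which fails for many other surfaces. The question of the optimal vanishing range for other varieties is raised in \cite[Remark 2.31]{Xu}.

From now on, $S$ is any connected smooth projective surface, $o\in S$ is any point, and $o_n\in S^{[n]}$ is a subscheme supported at $o$. When $p_g(S)>0$, Theorem \ref{theoV}, (i) only gives a bound for $\nu(S^{[n]},o_n)$ which is at least quadratic in $n$. Indeed, its hypothesis forces the $(g+1)$-th external power of $x-o_n$ to vanish for all $x$, while $S^{[n]}$ carries a holomorphic $2$-form with nonzero $n$-th power, so that $g\geq n$ by Mumford's theorem \cite{Mu}. Our main result says that (ii) nevertheless holds for all surfaces, up to an additive constant.

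\begin{theo}\label{theomain}
(i) The number $c(S,o):=\sup_{n\geq1}\big(\nu(S^{[n]},o_n)-2n\big)$ is finite. Thus, for all $n$,
$$\Gamma^m(S^{[n]},o_n)=0\quad{\rm for}\quad m>2n+c(S,o).$$

(ii) For all sufficiently large $n$, one has $\nu(S^{[n]},o_n)=2n+c(S,o)$.

(iii) The following conditions are equivalent: $c(S,o)=0$; $\Gamma^3(S,o)=0$; $\Gamma^{2n+1}(S^{[n]},o_n)=0$ for some $n\geq1$.
\end{theo}

The cohomological bound gives $c(S,o)\geq q(S)$. We will see in Subsection \ref{secex} that $c(S,o)$ is unbounded even among simply connected surfaces, and that (i) becomes false if $o_n$ is replaced by a very general point of $S^{[n]}$.

In order to make the constant explicit, we fix the following data for the whole paper.
\begin{itemize}
\item A very ample line bundle $L$ such that $r:=\dim|L|$ and the genus $g$ of the smooth members of $|L|$ satisfy
\begin{equation}\label{eqL}
3r>2g.
\end{equation}
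For $H$ ample and $k$ large, $L=kH$ has this property, since $r$ and $g$ are both asymptotic to $k^2\deg(H^2)/2$.
\item A connected reduced curve $D\subset S$ containing $o$, whose components span ${\rm NS}(S)_\Q$, and which supports cycles representing the Chow classes $K_S$, $c_2(S)$ and $L^2$. We denote by $h$ its geometric genus.
\end{itemize}
Here and below, the geometric genus of a reducible curve is the sum of the genera of the components of its normalization.

\begin{theo}\label{theobound}
One has $c(S,o)\leq 2g+2h$. If $q(S)=0$ and $p_g(S)>0$, then
$$c(S,o)\leq 2(g-r)+2h.$$
\end{theo}

\begin{rema}{\rm If $S$ is a $K3$ surface and $o$ lies on a rational curve, then $g=r$, and by \cite{BV} we can take for $D$ a union of rational curves. The second bound is then $0$, which is Theorem \ref{theoV}, (ii).}
\end{rema}

The finiteness of $c(S,o)$ is not a formal consequence of the finiteness of $\nu(S,o)$. If $\Gamma^3(S,o)\neq0$, each of the $n$ points could contribute $3$ rather than $2$ to $\nu(S^{[n]},o_n)$. What prevents this is the following result, or more exactly its refinement Theorem \ref{theoprecise}.

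\begin{theo}\label{theonilp}
Let $m\geq3$ and $N(m-2)>2g+2h$. Then the symmetrization under $\mathfrak{S}_{mN}$ of the external power $\Gamma^m(S,o)^{\times N}$ vanishes in $\CH(S^{mN})$.
\end{theo}

Recall that a cycle is smash-nilpotent if one of its external powers vanishes. Algebraically trivial cycles have this property (\cite{Voe}, \cite{V96}), and Voevodsky conjectured that all numerically trivial cycles do. Theorem \ref{theonilp} gives the following cases of his conjecture. For an abelian variety $A$, we denote by $\CH_i(A)_s$ the subspace of $\CH_i(A)$ on which $[k]_*$ acts by $k^{2i+s}$ for all $k$ (see \cite{B}).

\begin{coro}\label{corosmash}
(i) If $q(S)=0$ and the motive of $S$ is finite dimensional in the sense of \cite{Ki}, then $\Gamma^3(S,o)$ is smash-nilpotent.

(ii) For any abelian variety $A$ and any $s>0$, the elements of $\CH_2(A)_s$ are smash-nilpotent.
\end{coro}

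For odd $s$, statement (ii) is due to Kahn and Sebastian \cite{KS}. The analogous statement for $1$-cycles is due to Sebastian \cite{Se}, whose proof uses the modified diagonals of curves.

The idea of the proof is that $r$ general points of $S$ lie on a curve whose genus $g$ is not much larger than $r$, while multiplication by integers acts on the motive of its Jacobian with weights at most $2g$. For $K3$ surfaces, this is the geometry of the Beauville-Mukai system. The use of multiplication maps to kill modified diagonals comes from Moonen and Yin \cite{MY1}, who treated abelian schemes. The new point is a control of the degenerate curves which loses nothing, whatever the dimension of the family (Proposition \ref{propkey}). The method is specific to surfaces. In particular it says nothing about O'Grady's conjecture for the general deformation of the Hilbert scheme of a $K3$ surface.

Section \ref{sec2} is devoted to Proposition \ref{propkey}. We deduce Theorem \ref{theonilp} and Corollary \ref{corosmash} in Section \ref{sec3}. Theorems \ref{theomain} and \ref{theobound} are proved in Section \ref{sec4}, which ends with examples.

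\section{Families of $0$-cycles supported on curves}\label{sec2}

For a smooth projective variety $Y$, let
$$R(Y)=\bigoplus_{m\geq0}R^m(Y),\qquad R^m(Y):=\CH(Y\times S^m)^{\mathfrak{S}_m}.$$
For $\alpha\in\CH(Y\times S^m)$ and $\alpha'\in\CH(Y\times S^{m'})$, we write $\alpha\boxtimes\alpha'$ for the product of their pull-backs to $Y\times S^{m+m'}$. Averaging $\alpha\boxtimes\alpha'$ under $\mathfrak{S}_{m+m'}$ makes $R(Y)$ a commutative graded ring. Pull-backs in the variable $Y$ are ring morphisms, and push-forwards satisfy the projection formula. We write $\int_Y$ for the push-forward along a factor $Y$. With
$$\xi:=\Delta_S-S\times o\in R^1(S),$$
formula (\ref{eqdef}) reads $\Gamma^m(S,o)=\int_S\xi^m$. To \emph{contract} a factor $S$ with a class means to multiply by this class and to push forward along that factor. For example, contracting the second factor of $\xi$ with a divisor $H$ gives $H$.

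Let $e:=L^2/\deg(L^2)\in\CH_0(S)$. This class has degree $1$, and it is supported on $D$ as well as on every member of $|L|$. The following lemma is a variant of Murre's construction \cite{Mur}.

\begin{lemm}\label{lePi}
There is a correspondence $\Pi=\Delta_S-\rho\in\CH^2(S\times S)$, with $\rho$ supported on $D\times S$, whose action on the second factor annihilates $\CH^1(Y\times S)$ for every smooth projective $Y$.
\end{lemm}

\begin{proof}
Choose components $D_i$ of $D$ forming a basis of ${\rm NS}(S)_\Q$, and divisors $D_i^\vee$ representing the dual basis. Let $\rho_1=\sum_iD_i\times D_i^\vee$. Then $\Delta_S-\rho_1$ maps $\Pic(S)_\Q$ to $\Pic^0(S)_\Q$.

Let $\widetilde D$ be the normalization of $D$. Its Jacobian surjects onto ${\rm Alb}(S)$. Indeed, the map from $S$ to the cokernel contracts all the $D_i$, so it pulls back an ample class to a numerically trivial one, and is constant. Dually, $\Pic^0(S)\to\Pic^0(\widetilde D)$ has finite kernel, hence has a left inverse up to isogeny. This left inverse is induced by a divisor class on $\widetilde D\times S$. If $\rho_2$ is its image in $\CH^2(S\times S)$, then $\Delta_S-\rho_2$ annihilates $\Pic^0(S)_\Q$. We set
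$$\Pi=(\Delta_S-e\times S)\circ(\Delta_S-\rho_2)\circ(\Delta_S-\rho_1).$$
Every term in the expansion other than $\Delta_S$ is supported on $D\times S$. The composite of the two right-hand factors sends a divisor class on $Y\times S$ to a class which is torsion on each fiber $y\times S$. By the seesaw theorem, such a class is pulled back from $Y$, and it is then annihilated by $\Delta_S-e\times S$.
\end{proof}

When $q(S)=0$ we take $\rho_2=0$, so that $\Pi=\Delta_S-e\times S-\rho_1$. For $z\in\CH^2(Y\times S)$, we set
$$z^\sharp:=\Pi\circ z\in R^1(Y).$$
This operation commutes with pull-back and push-forward in $Y$.

\begin{coro}\label{corobir}
For connected $Y$, the class $z^\sharp$ depends only on the restriction of $z$ to the generic fiber $S_{\mathbb{C}(Y)}$.
\end{coro}

\begin{proof}
If this restriction vanishes, then $z$ is a sum of push-forwards of divisor classes on products $E\times S$, where $E$ is a desingularized divisor of $Y$. Lemma \ref{lePi} applies to each of them.
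\end{proof}

We can now prove the main result of this section.

\begin{prop}\label{propkey}
Let $B$ be a projective variety and let $\mathcal{C}\subset B\times S$ be a closed subset whose geometric fibers over $B$ are connected curves of geometric genus $\leq\gamma$. Let $Y\to B$ be a morphism with $Y$ smooth, projective and connected, and let $z\in\CH^2(Y\times S)$. Assume that
\begin{itemize}
\item[$(*)$] over the generic point $y$ of $Y$, the $0$-cycle $z_y$ has degree $0$ and vanishes in $\CH_0(S_y\setminus\mathcal{C}_y)$.
\end{itemize}
Then $(z^\sharp)^{2\gamma+1}=0$ in $R(Y)$.
\end{prop}

\begin{proof}
We first observe that $(*)$ is stable under pull-back by any morphism $Y'\to Y$ of smooth projective connected varieties. Indeed, $(Y\times S)\setminus\mathcal{C}_Y$ is smooth over $Y$, so by specialization \cite[20.3]{Fu} the vanishing in $(*)$ holds over every scheme-theoretic point of $Y$. Moreover, pull-back by a surjective generically finite morphism is injective on $R(Y)$. We may thus replace $Y$ by such a cover.

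Let $m=2\gamma+1$. We argue by induction on $\dim B$, and we may assume that $B$ is irreducible and that $Y\to B$ is surjective.

\medskip
{\it Step 1: Reduction to a family of Jacobians.} Let $K=\mathbb{C}(B)$. After replacing $B$ and $Y$ by generically finite covers, the normalization of the reduced curve $\mathcal{C}_K$ is a disjoint union of geometrically connected curves $C_i$, each of which has a $K$-point, and all the points lying over the singularities of $\mathcal{C}_K$ are $K$-rational. The abelian variety $A=\prod_i{\rm Jac}(C_i)$ has dimension $\leq\gamma$. Let $\overline A$ be a smooth projective variety with a morphism to $B$ whose generic fiber is $A$.

We push forward the Poincar\'e divisors on the $A\times_KC_i$ to $A\times_KS_K$, add them, and take the closure. This gives a class $z_A\in\CH^2(\overline A\times S)$. Its restriction over a point of $A$, with values in any extension of $K$, is the image in $S$ of the corresponding divisor class on $\bigsqcup_iC_i$. In particular $z_A$ satisfies $(*)$.

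By $(*)$ and the localization sequence, $z_y$ is the image of a $0$-cycle of total degree $0$ on $\bigsqcup_iC_{i,\mathbb{C}(Y)}$. We can add to this cycle differences of points having the same image in $\mathcal{C}_K$. As $\mathcal{C}_K$ is connected, we can arrange in this way that it has degree $0$ on each $C_i$. A positive multiple $kz_y$ then comes from a $\mathbb{C}(Y)$-point of $A$. After blowing up $Y$, this point is a morphism $f:Y\to\overline A$, and Corollary \ref{corobir} gives $kz^\sharp=f^*z_A^\sharp$. It is therefore enough to prove the vanishing of
$$w:=(z_A^\sharp)^m\in R(\overline A).$$

\medskip
{\it Step 2: Multiplication maps.} For $k\geq0$, let $G_k\subset\overline A\times_B\overline A$ be the closure of the graph of $[k]:A\to A$. Let $\widetilde G_k$ be a desingularization, with projections $u,v$ to $\overline A$. Thus $u$ is birational and $v=[k]\circ u$ at the generic point. The classes $v^*z_A$ and $k\,u^*z_A$ agree over the generic point of $\widetilde G_k$. By Corollary \ref{corobir} we get $v^*z_A^\sharp=k\,u^*z_A^\sharp$, and so
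\begin{equation}\label{eqmult}
G_k^*w=u_*v^*w=k^mw.
\end{equation}

By Deninger and Murre \cite{DM}, the class of the graph of $[k]$ in $\CH(A\times_KA)$ is a polynomial in $k$ of degree $\leq2\dim A<m$. Hence the cycle
$$G:=\sum_{k=0}^m(-1)^{m-k}\binom mk G_k$$
vanishes on the generic fiber of $\overline A\times_B\overline A\to B$. It is thus rationally equivalent to a combination of subvarieties $W$ lying over proper closed subsets of $B$ (there are none if $B$ is a point). Let $\widetilde W$ be a desingularization of such a $W$, and let $v:\widetilde W\to\overline A$ be the second projection. The class $v^*z_A$ satisfies $(*)$, and the image of $\widetilde W$ in $B$ has dimension $<\dim B$. The induction hypothesis gives $v^*w=0$. It follows that $G^*w=0$. On the other hand, by (\ref{eqmult}),
$$G^*w=\sum_{k=0}^m(-1)^{m-k}\binom mk k^m\,w=m!\,w.$$
Hence $w=0$.
\end{proof}

\section{Proof of Theorem \ref{theonilp}}\label{sec3}

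We set $\delta=2(g-r)$ if $q(S)=0$ and $p_g(S)>0$, and $\delta=2g$ otherwise. For $\alpha\in R(S)$, we denote by $\alpha_i\in R(S^l)$ its pull-back by the $i$-th projection. We will prove the following more precise statement.

\begin{theo}\label{theoprecise}
Let $l\geq1$. For $1\leq i\leq l$, let $\beta^{(i)}\in\CH_{d_i}(S)$ be either the fundamental class or a class supported on $D$. Then
$$(\beta^{(1)}\times\cdots\times\beta^{(l)})\cdot\xi_1^{a_1}\cdots\xi_l^{a_l}=0\quad{\rm in}\ R(S^l)$$
as soon as $\sum_ia_i>\sum_id_i+\delta+2h$.
\end{theo}

Theorem \ref{theonilp} is obtained by taking $l=N$, $\beta^{(i)}=[S]$, $a_i=m$, and applying $\int_{S^N}$.

Since $\rho$ is supported on $D\times S$, it acts trivially on $0$-cycles. We thus have
\begin{equation}\label{eqdec}
\xi=\eta+\rho+\epsilon\quad{\rm in}\ R^1(S),
\end{equation}
where $\eta:=(\Delta_S-S\times e)^\sharp=\Pi-S\times e$, and $\epsilon$ is the pull-back of $e-o=(e-o)^\sharp\in R^1({\rm pt})$. We first study the products of the $\eta_i$.

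\begin{lemm}\label{lenzd}
Assume that $q(S)=0$ and $p_g(S)>0$. Then multiplication by $Q:=\int_S\eta^2\in R^2({\rm pt})$ is injective on $R(Y)$ for every $Y$.
\end{lemm}

\begin{proof}
Here $\eta=\Delta_S-e\times S-S\times e-\rho_1$ is a symmetric idempotent correspondence. So $Q=\eta$ as a cycle on $S\times S$, and its self-intersection number is the rank $b>0$ of the transcendental cohomology of $S$. Let $E$ be the operator on $R^m(Y)$ given by the sum of the actions of $\eta$ on the $m$ factors. It is diagonalizable with nonnegative integer eigenvalues. Let $\Lambda:R^m(Y)\to R^{m-2}(Y)$ be $m(m-1)$ times the contraction of the last two factors with $\eta$. Multiplication by $Q$ raises the eigenvalue of $E$ by $2$, and $\Lambda$ lowers it by $2$. Distinguishing whether none, two or one of the contracted factors come from $Q$, we find the usual identity for a Laplacian,
$$\Lambda(Qw)=Q\,\Lambda w+2b\,w+4Ew.$$
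Suppose that $Qw=0$ with $w\neq0$. We may assume that $Ew=kw$. Let $i\geq1$ be minimal such that $\Lambda^iw=0$. Then $k-2(i-1)\geq0$, and
$$0=\Lambda^i(Qw)=\Big(\sum_{j=0}^{i-1}\big(2b+4(k-2j)\big)\Big)\Lambda^{i-1}w.$$
The coefficient is positive, which is a contradiction.
\end{proof}

\begin{lemm}\label{leeta}
For any $l\geq0$, if $\eta_1^{a_1}\cdots\eta_l^{a_l}\neq0$ in $R(S^l)$, then $\sum_i(a_i-2)\leq\delta$.
\end{lemm}

\begin{proof}
Through $r$ general points of $S$ passes a unique member of $|L|$. Let $Y\to S^r$ be a resolution of the resulting rational map $S^r\dashrightarrow|L|$. Every member of $|L|$ is connected. It has geometric genus $\leq g$, since by semistable reduction it is the image of a connected nodal curve of arithmetic genus $g$. It also supports $e$. For any integers $\lambda_1,\ldots,\lambda_r$, Proposition \ref{propkey} thus applies on $Y$ to the family of $0$-cycles
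$$(x_1,\ldots,x_r)\mapsto\sum_i\lambda_i(x_i-e).$$
We get $(\sum_i\lambda_i\eta_i)^{2g+1}=0$ in $R(S^r)$. As the $\lambda_i$ are arbitrary,
\begin{equation}\label{eqr}
\eta_1^{a_1}\cdots\eta_r^{a_r}=0\quad{\rm in}\ R(S^r)\quad{\rm for}\quad a_1+\cdots+a_r>2g.
\end{equation}

Consider now a nonzero product as in the lemma. Deleting the factors with $a_i\leq2$ leaves it nonzero and does not decrease $\sum_i(a_i-2)$. So we may assume that $a_i\geq3$ for all $i$. By (\ref{eqL}) and (\ref{eqr}), we then have $l<r$. Applying (\ref{eqr}) again, with the last $r-l$ exponents equal to $0$, we obtain $\sum_ia_i\leq2g$. This proves the lemma with $2g$ in place of $\delta$.

If $q(S)=0$ and $p_g(S)>0$, the class $\eta_1^{a_1}\cdots\eta_l^{a_l}\eta_{l+1}^2\cdots\eta_r^2$ is nonzero as well. Indeed, its push-forward to $S^l$ is $Q^{r-l}\eta_1^{a_1}\cdots\eta_l^{a_l}$, and Lemma \ref{lenzd} applies. Then (\ref{eqr}) gives $\sum_ia_i+2(r-l)\leq2g$, as required.
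\end{proof}

\begin{lemm}\label{leD}
In $R(\widetilde D^l)$, $l\geq0$, every monomial of degree $>2h$ in $\epsilon$ and the pull-backs of $\eta_1,\ldots,\eta_l$ vanishes.
\end{lemm}

\begin{proof}
We apply Proposition \ref{propkey} with $B$ a point and $\mathcal{C}=D$, on each component of $\widetilde D^l$, to the family $\lambda_0(e-o)+\sum_i\lambda_i(x_i-e)$. This gives $(\lambda_0\epsilon+\sum_i\lambda_i\eta_i)^{2h+1}=0$ for all integers $\lambda_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoprecise}]
By (\ref{eqdec}), the class under consideration is a combination of products
\begin{equation}\label{eqterm}
\epsilon^{k_0}\prod_{i=1}^l\big(\beta^{(i)}\rho^{b_i}\eta^{k_i}\big)_i,\qquad k_0+\sum_i(b_i+k_i)=\sum_ia_i.
\end{equation}
Assume that (\ref{eqterm}) is nonzero. By the moving lemma \cite[Lemma 3.5]{V}, $\rho$ can be represented by a cycle supported on $D'\times S$, where $D'\subsetneq S$ is a closed subset avoiding any given finite set. Each multiplication by $\rho$ thus lowers the dimension of the support in the first factor, and it follows that $b_i\leq d_i$ for all $i$.

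Let $I$ be the set of indices $i$ such that $d_i=2$ and $b_i=0$. Lemma \ref{leeta} gives
$$\sum_{i\in I}k_i\leq\sum_{i\in I}d_i+\delta.$$
For $i\notin I$, the class $\beta^{(i)}\rho^{b_i}$ is supported on $D\times S^{b_i}$, hence is pushed forward from $R(\widetilde D)$. By the projection formula and Lemma \ref{leD},
$$k_0+\sum_{i\notin I}k_i\leq2h.$$
Adding these two inequalities and $\sum_{i\notin I}b_i\leq\sum_{i\notin I}d_i$, we obtain $\sum_ia_i\leq\sum_id_i+\delta+2h$.
\end{proof}

\subsection{Application to smash-nilpotence}

We use here covariant Chow motives, so that a $2$-cycle of a motive $M$ is a morphism $\mathbb{L}^{\otimes2}\to M$, where $\mathbb{L}$ is the Lefschetz motive.

\begin{lemm}\label{leeven}
Let $M$ be a motive with $\bigwedge^{d+1}M=0$, and let $\phi$ be a $2$-cycle of $\Sym^mM$ whose $N$-th power vanishes in $\Sym^{mN}M$. Then $\phi$ is smash-nilpotent.
\end{lemm}

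\begin{proof}
Let $V=\Q^d$ and $W=\Sym^mV$. For $k\geq N$, consider the map of ${\rm GL}(V)$-modules
$$\Sym^kW\longrightarrow\Sym^{k-N}W\otimes\Sym^NW\longrightarrow\Sym^{k-N}W\otimes\Sym^{mN}V.$$
The image of its transpose is the degree $k$ part of the ideal generated by the equations $w^N=0$ on $W$. Their only solution in $W_{\mathbb{C}}$ is $w=0$. By the Nullstellensatz, the map is injective for large $k$, and it then has an equivariant left inverse. By Schur-Weyl duality, the vanishing of $\bigwedge^{d+1}M$ provides a tensor functor from polynomial representations of ${\rm GL}(V)$ to motives which sends $V$ to $M$. The same map with $M$ in place of $V$ thus has a left inverse. As it annihilates $\phi^{\otimes k}$, we get $\phi^{\otimes k}=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corosmash}]
In case (i), the motive of $S$ is finite dimensional and has no odd cohomology, so one of its exterior powers vanishes \cite{Ki}. The result follows from Theorem \ref{theonilp} and Lemma \ref{leeven}.

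For (ii), we may assume by \cite{KS} that $s$ is even, and we write $4+s=2m$ with $m\geq3$. Smash-nilpotent cycles form a subspace which is stable under correspondences. It thus suffices to treat the component $\alpha\in\CH_2(A)_s$ of $f_*[S]$, for a morphism $f:S\to A$ from a smooth projective surface. Translating $f$ changes $\alpha$ by an algebraically trivial cycle, so we may assume that $f(o)=0$.

Let $\bigoplus_iM_i$ be the Deninger-Murre decomposition of the motive of $A$, with $[k]_*=k^i$ on $M_i$, and let $\pi_2$ be the projector onto $M_2$. The diagonal $A\to A^m$ followed by $\pi_2^{\otimes m}$ vanishes on $M_i$ for $i\neq2m$. It is split injective on $M_{2m}$, because the motive of $A$ is the symmetric coalgebra on $M_1$ \cite{Ku}. As $\pi_2$ annihilates the class of the origin, this morphism sends $\alpha$ to
$$\phi=(\pi_2\circ f_*)^{\otimes m}\,\Gamma^m(S,o).$$
By Theorem \ref{theonilp}, a power of $\phi$ vanishes in the symmetric algebra of $M_2$. Since an exterior power of $M_2$ vanishes \cite{Ki}, Lemma \ref{leeven} shows that $\phi$, hence also $\alpha$, is smash-nilpotent.
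\end{proof}

\section{Hilbert schemes}\label{sec4}

\subsection{Proof of Theorem \ref{theobound}}

We reduce the problem to self-products of $S$ by means of tautological classes, as is done for $K3$ surfaces in \cite{V08} and \cite{BFMS}. Let $\cZ_n\subset S^{[n]}\times S$ be the universal subscheme, and define in $\CH(S^{[n]}\times S)$
$$\tau_2:=[\cZ_n]-n\,(S^{[n]}\times o),\qquad\tau_k:=\ch_k(\cO_{\cZ_n})\quad(k\geq3).$$
Thus $\ch(\cO_{\cZ_n})=n\,(S^{[n]}\times o)+\sum_{k\geq2}\tau_k$, and every $\tau_k$ restricts to $0$ on $o_n\times S$.

\begin{lemm}\label{letaut}
The integer $\nu(S^{[n]},o_n)$ is the largest $m$ for which one of the cycles
\begin{equation}\label{eqtau}
\int_{S^{[n]}}\tau_{k_1}\boxtimes\cdots\boxtimes\tau_{k_m}\in\CH(S^m)
\end{equation}
is nonzero.
\end{lemm}

\begin{proof}
Let $X=S^{[n]}$. The $\tau_k$ are correspondences from $X$ to $S$ which annihilate $o_n$. Hence (\ref{eqtau}) is the image of $\Gamma^m(X,o_n)$ under $\tau_{k_1}\otimes\cdots\otimes\tau_{k_m}$, and it vanishes for $m>\nu(X,o_n)$.

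For the converse, let $\mathcal{I},\mathcal{I}'$ be the two universal ideal sheaves on $X\times X\times S$, and let $\pi$ be the projection to $X\times X$. For any smooth projective surface one has
$$\Delta_X=c_{2n}\big(R\pi_*R\mathcal{H}om(\mathcal{I},\mathcal{I}')[1]\big)\quad{\rm in}\ \CH(X\times X).$$
This is the case of equal lengths in the formula of Gholampour and Thomas \cite{GT} for the class of the nested Hilbert scheme. By Grothendieck-Riemann-Roch, $\Delta_X$ is thus a polynomial in classes $T\circ\tau_k$, where the $T$ are correspondences from $S$ to $X$, with coefficients pulled back from the second factor. Restricting to $o_n\times X$, we see that the constant term of this polynomial is $X\times o_n$. Every monomial of $\Delta_X-X\times o_n$ therefore involves at least one $\tau_k$. By (\ref{eqdef}), $\Gamma^m(X,o_n)$ is then a sum of images under correspondences of cycles (\ref{eqtau}) with at least $m$ factors.
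\end{proof}

Let us call \emph{standard} a cycle on $S^u$ of the form $j_*(\beta^{(1)}\times\cdots\times\beta^{(l)})$, where $j:S^l\to S^u$ is the inclusion of a partial diagonal and each $\beta^{(i)}$ is one of $[S]$, $K_S$, $K_S^2$, $c_2(S)$.

\begin{lemm}\label{leEGL}
Fix $t\geq0$ and $k_1,\ldots,k_t\geq3$, and let $\theta=\tau_{k_1}\boxtimes\cdots\boxtimes\tau_{k_t}\in\CH(S^{[n]}\times S^t)$. There are cycles $\theta_i\in\CH(S^i\times S^t)$, $i\geq0$, independent of $n$ and zero for large $i$, such that for all $n$ and $M$
\begin{equation}\label{eqEGL}
n!\int_{S^{[n]}}\theta\cdot\tau_2^M=\sum_{i=0}^n\binom ni\int_{S^n}(S^{n-i}\times\theta_i)\cdot(\xi_1+\cdots+\xi_n)^M\quad{\rm in}\ R(S^t).
\end{equation}
Each $\theta_i$ is a combination of standard cycles of dimension $\leq2i-t$. If $t=0$, then $\theta_0=1$ and the other $\theta_i$ vanish.
\end{lemm}

\begin{proof}
We use the induction of Ellingsrud, G\"ottsche and Lehn \cite{EGL}. The nested Hilbert scheme $S^{[n-1,n]}$ is smooth. It has a generically finite morphism $\psi$ of degree $n$ to $S^{[n]}$, a birational morphism $\sigma$ to $S^{[n-1]}\times S$, and a divisor class $\zeta$ such that
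\begin{equation}\label{eqnested}
\psi^*\ch(\cO_{\cZ_n})=\sigma^*\ch(\cO_{\cZ_{n-1}})+\exp(\zeta)\,\sigma^*\ch(\cO_{\Delta_S}),\qquad\sigma_*\zeta^k=(-1)^kc_k(\cO_{\cZ_{n-1}}).
\end{equation}
The first identity holds on $S^{[n-1,n]}\times S$. In codimension $2$ it gives $\psi^*\tau_2=\sigma^*(\tau_2+\xi)$.

Let $F$ be a polynomial in the following classes on $S^{[n]}\times S^u$: the diagonals between two factors $S$, the Chern classes of these factors, and the classes $\ch_k(\cO_{\cZ_n})$ attached to these factors. Such an expression makes sense for every $n$. We compute $\sigma_*\psi^*F$ on $S^{[n-1]}\times S^{u+1}$ by expanding with (\ref{eqnested}). The terms which never use the summand $\exp(\zeta)\,\sigma^*\ch(\cO_{\Delta_S})$ give back the expression $F$, and do not involve the new factor $S$. The other terms give an expression $\partial F$ of the same kind, which is independent of $n$. Each monomial of $\partial F$ contains a diagonal joining the new factor to a factor which occurs in $F$.

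Starting from $F=\theta$, we repeat this operation $n$ times. The degrees of the maps $\psi$ give the factor $n!$, and $\tau_2$ is replaced by $\xi_1+\cdots+\xi_n$. There are $\binom ni$ ways of applying $\partial$ at exactly $i$ of the steps, and the results differ by a permutation of the factors of $S^n$. This proves (\ref{eqEGL}), where $\theta_i$ is the value of $\partial^i\theta$ on $S^{[0]}\times S^{i+t}$.

The cycle $\theta_i$ is a polynomial in diagonals and Chern classes. Since $\Delta_S^2=\Delta_{S*}c_2(S)$, it is a combination of standard cycles. Its dimension is $2i-\sum_j(k_j-2)\leq2i-t$. Finally, each of the $i$ new factors is joined by a chain of diagonals to one of the $t$ original factors. The standard cycles which occur thus have dimension $\leq2t$, so $\theta_i=0$ for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theobound}]
Let $m>2n+\delta+2h$. By Lemma \ref{letaut}, we have to show that the cycles (\ref{eqtau}) vanish. Up to a permutation and the factor $n!$, each of them is the left hand side of (\ref{eqEGL}) for some $t$ and $M$ with $t+M=m$. The cycle $S^{n-i}\times\theta_i$ is a combination of standard cycles $j_*(\beta^{(1)}\times\cdots\times\beta^{(l)})$ of dimension $\leq2n-t$. The classes $K_S$, $K_S^2$ and $c_2(S)$ are supported on $D$. Moreover $j^*(\xi_1+\cdots+\xi_n)^M$ is a combination of monomials of degree $M$ in $\xi_1,\ldots,\xi_l$. Since
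$$M=m-t>(2n-t)+\delta+2h,$$
all the terms vanish by Theorem \ref{theoprecise}.
\end{proof}

\subsection{Proof of Theorem \ref{theomain}}

Statement (i) follows from Theorem \ref{theobound}. In the proofs of (ii) and (iii), $H$ is an ample divisor on $S$.

\begin{proof}[Proof of (ii)]
Let $c=c(S,o)$, and choose $n_0$ with $\nu(S^{[n_0]},o_{n_0})=2n_0+c$. By Lemma \ref{letaut}, there are $\theta$ and $M$ as in Lemma \ref{leEGL}, with $t+M=2n_0+c$, such that $\int_{S^{[n_0]}}\theta\cdot\tau_2^M\neq0$. For $N\geq0$ and $n=n_0+N$, let $J(N)\in R^M(S^t)$ be obtained from $\int_{S^{[n]}}\theta\cdot\tau_2^{M+2N}$ by contracting $2N$ of the last factors with $H$. We have $J(0)\neq0$. By Lemma \ref{letaut}, it suffices to prove that $J(N)\neq0$ for large $N$. We will show that, suitably normalized, $J(N)$ is a polynomial function of $N$.

We complete the rings $R(Y)$ with respect to their grading, and define polynomials in a variable $s$ by
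$$P(s)=\int_S\exp(\xi+sH)=P_0+P_1s+P_2s^2,\qquad
\Theta_i(s)=\frac1{i!}\int_{S^i}\theta_i\cdot\exp\Big(\sum_{j=1}^i(\xi_j+sH_j)\Big).$$
The degree $0$ term of $P_2$ is the nonzero number $\kappa=\deg(H^2)/2$. By (\ref{eqEGL}), $J(N)/(M!\,(2N)!)$ is the degree $M$ part of the coefficient of $s^{2N}$ in
$$\sum_{i\leq n}\Theta_i(s)\,\frac{P(s)^{n-i}}{(n-i)!}.$$
Write $\Theta_i(s)=\sum_u\Theta_{i,u}s^u$. The coefficient in question is
$$\sum\Theta_{i,u}\,\frac{P_0^a}{a!}\,\frac{P_1^b}{b!}\,\frac{P_2^{N-v}}{(N-v)!},$$
where the sum is over the nonnegative integers $i,u,a,b,v$ such that $u+b=2v$ and $2a+b=2n_0-2i+u$, the terms with $v>N$ being omitted. Only finitely many $\Theta_{i,u}$ are nonzero, so the indices run over a finite set which is independent of $N$. Now
$$\frac{N!}{\kappa^N}\cdot\frac{P_2^{N-v}}{(N-v)!}=N(N-1)\cdots(N-v+1)\,\kappa^{-v}\,(P_2/\kappa)^{N-v}.$$
In each degree the right hand side is polynomial in $N$, and it vanishes for $0\leq N<v$. Hence $N!\,J(N)/(\kappa^N(2N)!)$ is given for all $N\geq0$ by a polynomial in $N$ with coefficients in $R^M(S^t)$. It is nonzero at $N=0$, so it has only finitely many zeros.
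\end{proof}

\begin{proof}[Proof of (iii)]
Assume that $\Gamma^3(S,o)=0$. Then $\xi^3=0$ by \cite[Proposition 2.2]{V}. Contracting one or two factors with $K_S$, we get $K_S\cdot\xi^2=0$ and $K_S^2\cdot\xi=0$. Contracting two factors with $\Delta_S$, we get $(c_2(S)-2o)\cdot\xi=0$. As $o\cdot\xi=0$, this gives $c_2(S)\cdot\xi=0$. The conclusion of Theorem \ref{theoprecise} thus holds for standard cycles with $0$ in place of $\delta+2h$. The proof of Theorem \ref{theobound} then gives $c(S,o)\leq0$, hence $c(S,o)=0$.

The condition $c(S,o)=0$ implies $\Gamma^{2n+1}(S^{[n]},o_n)=0$ for all $n$. Assume finally that this vanishing holds for one value of $n$. By Lemma \ref{letaut} and (\ref{eqEGL}),
$$\int_{S^n}(\xi_1+\cdots+\xi_n)^{2n+1}=0.$$
We apply the correspondence $\Delta_S-o\times S$ to each factor of $S^{2n+1}$. This replaces $\xi$ by $\xi'=\xi-o\times S$. We have $\int_S1=\int_S\xi'=0$, and $\xi'^a=\xi^a$ for $a\geq2$. Only the monomials in which every exponent is at least $2$ survive, and we obtain
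$$\Gamma^2(S,o)^{n-1}\cdot\Gamma^3(S,o)=0\quad{\rm in}\ R({\rm pt}).$$
It remains to see that $\Gamma^2(S,o)$ is not a zero divisor. Let $\partial_H$ be the derivation of $R({\rm pt})$ given on $R^m({\rm pt})$ by $m$ times the contraction of the last factor with $H$. Then $\partial_H^2\Gamma^2(S,o)=2\deg(H^2)\neq0$. If $w\neq0$ and $k$ is maximal with $\partial_H^kw\neq0$, the Leibniz rule shows that $\partial_H^{k+2}(\Gamma^2(S,o)\cdot w)$ is a nonzero multiple of $\partial_H^kw$. Hence $\Gamma^2(S,o)\cdot w\neq0$.
\end{proof}

\subsection{Examples}\label{secex}

We conclude by showing that neither the constant nor the choice of base point can be dispensed with in Theorem \ref{theomain}, (i). Let $S_0$ be a $K3$ surface and let $o\in S_0$ be a point lying on a rational curve.

\begin{prop}
(i) Let $S$ be the blow-up of $S_0$ at $k$ very general points. Then $\nu(S^{[n]},o_n)\geq2n+k$ for all $n\geq k$.

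(ii) For a very general point $a\in S_0^{[n]}$, one has $\nu(S_0^{[n]},a)\geq3n$.
\end{prop}

\begin{proof}
For very general $x_1,\ldots,x_k\in S_0$, we have
\begin{equation}\label{eqMum}
(x_1+\cdots+x_k-k\,o)^{\times k}\neq0\quad{\rm in}\ \CH_0(S_0^k).
\end{equation}
Indeed, if $\omega$ is the holomorphic $2$-form of $S_0$, this family of $0$-cycles pulls back $\prod_ip_i^*\omega$ to $(\sum_ip_i^*\omega)^k\neq0$, and Mumford's theorem \cite{Mu} applies. Let $H$ be an ample divisor on $S_0$. By \cite{BV}, $H^2$ is a multiple of $o$.

(i) Let $x_1,\ldots,x_k$ be the blown-up points and $E_1,\ldots,E_k$ the exceptional curves. We identify $\CH_0(S^l)$ with $\CH_0(S_0^l)$. In $\int_{S^n}(\xi_1+\cdots+\xi_n)^{2n+k}$, we contract two factors with each $E_i$ and $2n-2k$ factors with $H$. We have $E_i\cdot E_j=0$ for $i\neq j$, $E_i\cdot H=0$ and $E_i^2=-x_i$. The result is therefore a nonzero multiple of the cycle (\ref{eqMum}), and we conclude by (\ref{eqEGL}) and Lemma \ref{letaut}.

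(ii) Let $a=\{x_1,\ldots,x_n\}$. The correspondence $[\cZ_n]-S_0^{[n]}\times(x_1+\cdots+x_n)$ annihilates $a$. We apply it to each factor of $\Gamma^{3n}(S_0^{[n]},a)$ and contract $2n$ factors with $H$. This gives a nonzero multiple of the cycle (\ref{eqMum}) with $k=n$.
\end{proof}

\end{document}
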